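\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\theoremstyle{plain}
\newtheorem{setting}{Setting}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}{Lemma}[subsection]
\newtheorem{prop}[lemm]{Proposition}
\def\C{\mathbf C}\def\R{\mathbf R}\def\Q{\mathbf Q}\def\P{\mathbf P}
\def\Lef{\mathbf L}\def\f{\mathbf f}
\def\sQ{\mathscr Q}\def\sT{\mathscr T}\def\sF{\mathscr F}\def\sG{\mathscr G}
\def\sL{\mathscr L}\def\sE{\mathscr E}\def\sK{\mathscr K}\def\sH{\mathscr H}
\def\sC{\mathscr C}\def\sN{\mathscr N}\def\sP{\mathscr P}
\def\RG{\mathrm R\Gamma}
\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Hol}{Hol}\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\Mor}{Mor}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}\DeclareMathOperator{\Jac}{Jac}

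\begin{document}
\title{Motivic height zeta functions of affine complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the motivic form of Manin's conjecture for integral points, in the
weight topology and over any complex curve, for a general affine hypersurface
of degree $d$ in $n\geq d+3$ variables. More generally, we treat complete
intersections whose boundary has index at least $3$ and no accumulating
subvariety. We also determine the stable cohomology of the moduli spaces.
\end{abstract}
\maketitle

The conjectures of Hardy--Littlewood and Manin predict that integral points of
large height on a log Fano variety are counted by a product of local densities.
For an affine hypersurface of degree~$d$ in $n$ variables, the log Fano
condition reads $n>d$. Over the function field of a complex curve, the points
of given height form a variety, and one replaces their number by the class of
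this variety in a Grothendieck ring. Following a suggestion of Peyre,
Chambert-Loir and Loeser~\cite{CLL} carried this out for partial equivariant
compactifications of vector groups. Bilu~\cite{Bilu} then introduced motivic
Euler products and treated rational points on the same varieties. For integral
points on toric varieties, see~\cite{CLT}.

Without a group, the usual tool is the circle method. Its geometric and motivic
forms, due to Browning--Sawin~\cite{BS} and Bilu--Browning~\cite{BB}, need
$n$ to be exponentially large in~$d$; see also~\cite{Burel}. Over finite
constant fields, Hase-Liu~\cite{HL1} has reached quadratically many variables,
and the range $n>2d$ is known for Waring's problem~\cite{Sawin,HL2}. We use a
different method, which works for $n\geq d+3$.

\begin{setting}
Let $C$ be a smooth projective connected complex curve of genus~$g$, let
$S\subset C$ be finite and non-empty, and put $C_0=C\setminus S$.
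\end{setting}

\begin{setting}
Let $f_1,\dots,f_r\in\C[y_1,\dots,y_n]$ have degrees $d_i\geq2$, and let
$\f(y,z)$ be the family of their homogenizations. We suppose that
$X=\{\f=0\}\subset\P^n$ and $D=X\cap\{z=0\}$ are smooth complete intersections.
Put $U=X\setminus D$, $u=\dim U$ and $\iota=n-\sum d_i$.
\end{setting}

The log-anticanonical bundle is then $\mathscr O_X(\iota)$. The Fujita
invariant $a(V,-K_D)$ of a subvariety $V\subset D$ is the least~$t$ such that
$K_{V'}-tK_D$ is pseudo-effective on a resolution $V'$ of~$V$.

\begin{setting}
We suppose that $\iota\geq3$, and that $a(V,-K_D)<1$ for every subvariety
$V\subsetneq D$ of positive dimension.
\end{setting}

Jovinelly, Lehmann and Riedl~\cite[Theorem~1.9]{JLR} proved the last condition
for a general hypersurface $D\subset\P^{n-1}$ of degree $d\leq n-3$.
\emph{Our results thus apply to every smooth affine hypersurface of degree
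$d\geq2$ in $n\geq d+3$ variables whose leading form is general.}

For an effective divisor $E$ on~$C$, let $M_E$ be the variety of morphisms
$\phi\colon C\to X$ with $\phi^*D=E$. The integral points $C_0\to U$ of
log-anticanonical height~$h$ form the disjoint union $M_{U,h}$ of the $M_E$
with $\supp E\subset S$ and $\iota\deg E=h$. The height zeta function is
\[ Z_U(T)=\sum_{h\geq0}[M_{U,h}]\,T^h. \]
We take classes, by means of cohomology with compact supports, in the
Grothendieck ring of mixed Hodge structures, completed for weights tending
to~$-\infty$. Let $\Lef$ be the class of the affine line. The reduced homology
of~$U$ lies in degree~$u$. For a curve~$C'$, the motivic Euler product of the
local densities is the convergent series
\[ \mathfrak S(C')=\prod_{x\in C'}\frac{[U]}{\Lef^{u}}
 =\sum_{j\geq0}\Big[\big(H^*_c(\Conf_jC')\otimes
   H_u(U)^{\otimes j}\big)^{S_j}\Big]. \]
Here $\Conf_j$ is the ordered configuration space, $H_u(U)$ is placed in
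degree~$-u$, and the usual sign rules apply.

\begin{theo}\label{main}
In Settings~1, 2 and~3, the difference between $Z_U(T)$ and the rational function
\[ \Lef^{u(1-g)}\,\mathfrak S(C_0)\left(\frac{[U]}{\Lef^u}
 +(1-\Lef^{-1})\frac{[D]}{\Lef^{u-1}}\,
 \frac{(\Lef T)^\iota}{1-(\Lef T)^\iota}\right)^{|S|} \]
is a power series which converges at $T=\Lef^{-1}$. In particular,
$(1-\Lef^\iota T^\iota)^{|S|}Z_U(T)$ converges there to the invertible element
\[ \Lef^{u(1-g)}\,\mathfrak S(C_0)
   \big((1-\Lef^{-1})\Lef^{1-u}[D]\big)^{|S|}. \]
\end{theo}

The Clemens complex of $D$ is a point, so the order $|S|$ of the pole is the
one suggested by~\cite{CLL}.

\begin{coro}\label{coro}
For $\deg E$ large, $M_E$ is irreducible of dimension $\iota\deg E+u(1-g)$.
For $e$ large, $M_{U,\iota e}$ has $\binom{e+|S|-1}{|S|-1}$ irreducible
components.
\end{coro}

Both statements come from a topological theorem. Let $Y$ be the affine cone
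over~$D$ without its vertex, and let $z$ be the canonical section of
$\mathscr O(E)$. The conditions $\f(y,z(t))=0$ and $(y,z(t))\neq0$, for
$y\in\mathscr O(E)_t^n$, define a smooth morphism $\sE\to C$. Its fibre is $Y$
over $\supp E$ and $U$ elsewhere, and $M_E$ is its space of sections. Given a
finite set $P\supset\supp E$ and $a\in\prod_{x\in P}\sE_x$, let $M_E(a)$ be the
space of sections with value~$a$ on~$P$. At a pole, this prescribes the
leading coefficient.

\begin{theo}\label{topo}
In Settings~1, 2 and~3, let $\nu$ and $\ell$ be integers. If $\deg E$ is large
enough, then for all $P$ with $|P|\leq\ell$ and all~$a$, the inclusion of
$M_E(a)$ in the corresponding space of continuous sections induces an
isomorphism on $H^i(\,\cdot\,,\Q)$ for $i<\nu$. The latter space is weakly
equivalent to the space of continuous maps $C\to U$ sending $P$ to a base point.
\end{theo}

For $C=\P^1$ and $P=\{\infty\}$, these are the spaces of polynomial curves
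studied in~\cite{BS}, and the limit is the double loop space of~$U$.

In contrast with~\cite{CLL}, Theorem~\ref{main} concerns the Hodge realization
only, and does not assert that $Z_U(T)$ is rational. We give no rate of
convergence, and we do not treat $\iota=1$ or $\iota=2$.

The proof degenerates $U$ to the cone over~$D$. Integral points then specialize
to curves in~$D$ with base points, and we remove the base points by an induction
in the manner of Segal~\cite{Segal}. The comparison with continuous maps is
modelled on the conjecture of Cohen--Jones--Segal~\cite{CJS} for projective
targets, a stabilized form of which is proved in~\cite{Stab}. The idea of
deducing a product formula from the acyclicity of a space of rational maps is
due to Gaitsgory and Lurie~\cite{Ga,GL}.

Section~\ref{s1} presents the local-to-global principle which replaces the
Poisson formula. Section~\ref{s2} states the results that we borrow, and
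Section~\ref{s3} introduces the spaces of solutions. In Section~\ref{s4} we
prove the theorems, admitting three local propositions. These are established
in Sections~\ref{s5} and~\ref{s6}.

\section{A local-to-global principle for continuous sections}\label{s1}

This section gives a finite form of the covering property used
in~\cite{Weiss,GL}. Cohomology has complex coefficients until~\S\ref{concl}.
We write $\mathrm D^{\geq\nu}$ for the complexes without cohomology in degrees
$<\nu$. A \emph{cube} is a family of complexes $(C_I)_{I\subset I_0}$, for a
finite set~$I_0$, with compatible maps $C_{I'}\to C_I$ for $I\subset I'$. Its
total complex $\Tot$ is formed from the $C_I[\,|I|\,]$.

\subsection{Covers by discs}

\begin{lemm}\label{cover}
Let $P\subset C$ be finite and let $k\geq1$. There are closed semialgebraic
subsets $K_1,\dots,K_k$ of~$C$, containing $P$ in their interiors, such that:
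\begin{enumerate}
\item every point of $C$ lies outside at most two of them;
\item for $I\neq\emptyset$, the set $K_I=\bigcap_{i\in I}K_i$ is a finite
disjoint union of closed discs, each containing at most one point of~$P$.
\end{enumerate}
\end{lemm}
\begin{proof}
Take a triangulation of $C$ with the points of $P$ in distinct open triangles,
and take $k$ small perturbations of its $1$-skeleton in general position. No
three of these graphs meet. Any union of them is connected and contains a graph
whose faces are discs, so its faces are discs. Let $K_i$ be the complement of
an open regular neighbourhood of the $i$th graph, all these neighbourhoods being
taken in one sufficiently fine triangulation.
\end{proof}

We put $K_\emptyset=C$.

\subsection{Spaces of sections}\label{sections}

Consider a fibre bundle over $C$ whose fibre is $2$-connected with finite Betti
numbers. Let $I_0\subset\{1,\dots,k\}$, and prescribe values on a finite subset
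$Q$ of~$K_{I_0}$. Let $\Top(K)$ be the space of continuous sections over~$K$
with these values on $Q\cap K$.

\begin{lemm}\label{weiss}
The total complex of $(\RG(\Top(K_I)))_{I\subset I_0}$ lies in
$\mathrm D^{\geq|I_0|/2}$.
\end{lemm}
\begin{proof}
Triangulate $C$ so that $Q$ and the $K_i$ are subcomplexes. For each
simplex~$\sigma$, the map $\Top(\sigma)\to\Top(\partial\sigma)$ is a fibration
with simply connected base and connected fibre of finite type. By induction on
$\dim\sigma$, choose for it a relative Sullivan model, with a space $V_\sigma$
of generators of positive degrees. By the Eilenberg--Moore theorem
\cite[\S15]{FHT}, the free graded-commutative algebra $\mathscr A(K)$ on
$\bigoplus_{\sigma\subset K}V_\sigma$ is a model of $\Top(K)$, functorial in
the subcomplex~$K$.

Each $\mathscr A(K)$ is spanned by monomials, and
$\mathscr A(K_I)=\bigcap_{i\in I}\mathscr A(K_i)$. The total complex is
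therefore quasi-isomorphic to $\mathscr A(C)/\sum_{i\in I_0}\mathscr A(K_i)$.
A monomial which survives in this quotient involves at least $|I_0|/2$
simplices, by Lemma~\ref{cover}(1).
\end{proof}

By the Leray--Serre spectral sequence, the bound persists when the prescribed
values vary in a parameter space carrying a local system.

The lemma also applies to $\sE\to C$, with $Q=P\supset\supp E$. Indeed, this map
is a submersion and is trivial outside~$P$. Hence evaluation of continuous
sections on~$P$ is a fibration, and the sections over a small disc around
$x\in P$ with given value at~$x$ form a weakly contractible space. As $U$ is
simply connected (\S\ref{depth}), it follows that $\Top(K_I)$ is weakly
equivalent, functorially in~$I$, to the space of maps $(K_I,P)\to(U,*)$. This
proves the last sentence of Theorem~\ref{topo}.

\section{Further preliminaries}\label{s2}

\subsection{Depth and connectivity}\label{depth}

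A constructible complex on a complex analytic space has \emph{depth $\geq p$}
if it belongs to ${}^{\mathrm p}\mathrm D^{\geq p}$ for the middle perversity.
This means that its local cohomology along any subvariety of dimension~$s$
vanishes in degrees $<p-s$. A local system on a manifold of dimension~$p$ has
depth~$\geq p$. We use the following facts (\cite[\S10.3]{KS},
\cite[Chapter~6]{Sch}).
\begin{itemize}
\item Depth bounds are preserved by direct images under immersions. They add in
external products, and increase by the relative dimension under smooth pull-back.
\item Restriction to the zero set of $q$ functions lowers the depth by at
most~$q$. Taking nearby cycles lowers it by at most~$1$.
\item On an affine variety, depth $\geq p$ implies $H^i_c=0$ for $i<p$. This
holds for analytically constructible complexes as well.
\end{itemize}

One has $u\geq r+\iota\geq4$. The cone over $D$ is an isolated complete
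intersection singularity. Its link is homotopy equivalent to~$Y$, and its Milnor
fibre is diffeomorphic to~$U$. By~\cite{Hamm}, $Y$ is $2$-connected and $U$ is
homotopy equivalent to a wedge of $u$-spheres.

\subsection{The Oka principle}\label{oka}

An, Du, Guo, Wang and Xie~\cite{Oka} proved that every smooth projective
rationally connected complex variety is an Oka manifold. So $D$ is Oka, and so
is the $\C^*$-bundle $Y$ over it. The parametric Oka principle with jet
interpolation~\cite[Chapter~5]{Fo} gives the following statement. \emph{Let $K$
be a finite disjoint union of closed discs. The maps to~$Y$, holomorphic
near~$K$, with given jets at finitely many points of~$K$, form a space weakly
equivalent to that of the continuous maps $K\to Y$ with the same values at these
points.} Here the first space is a homotopy colimit over the neighbourhoods
of~$K$.

The same holds when the points and the jets vary in a manifold, the points
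remaining distinct. Indeed, a submersion is a microfibration, this property
passes to increasing unions, and a map from a microfibration to a fibration
which is a weak equivalence on the fibres is a weak equivalence~\cite{Ra}.

\subsection{Curves on the boundary}

Let $\Mor_e(C,D)$ be the space of morphisms of degree~$e$.

\begin{prop}\label{dominant}
One has $\dim\Mor_e(C,D)\leq\iota e+u-1$. Given~$s$, for $e$ large, every
irreducible subvariety of $\Mor_e(C,D)$ of dimension $\geq\iota e-s$ sweeps out
a dense subset of $C\times D$.
\end{prop}
\begin{proof}
By \cite[Theorem~1.8]{JLR}, if all subvarieties of a smooth Fano variety $D$
have Fujita invariant $\leq1$, then the components of $\Mor(C,D)$ exceed their
expected dimension by at most $g\dim D$. This is the first assertion.

For the second, we use a theorem of Lehmann, Riedl and Tanimoto
\cite[Theorem~1.14]{LRT}. Let $\mathscr V$ be a smooth projective variety, flat
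with connected fibres over~$C$, with a $C$-morphism to $C\times D$ which is
generically finite onto its image. Consider a dominant component of its space of
sections, and the component of $\Mor(C,D)$ to which it maps. If the dimension of
the first is at least that of the second minus~$s'$, and if the degree is large
in terms of $(C,D,s')$, then the generic fibre of $\mathscr V$ has Fujita
invariant $\geq1$.

Apply this to a resolution of the subvariety swept out by our family. A very
general fibre has Fujita invariant $\geq1$, hence maps onto~$D$ by Setting~3.
\end{proof}

\section{Setup and notation}\label{s3}

\subsection{Spaces of solutions}

Let $A$ be a line bundle of large degree $e$ on~$C$. Put
\[ N=\iota e+u(1-g)=n\,h^0(A)-\sum h^0(A^{d_i}),\qquad \delta=\sum(d_i-1). \]
Let $Y_A\subset A^n$ be the bundle with fibre~$Y$ defined by $\f(y,0)=0$ and
$y\neq0$.

A \emph{multidisc} is a finite union of open discs in~$C$ with analytic
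boundaries and disjoint closures. Let $O$ be a multidisc or $C$ itself, and let
$\sH(O,A)$ be the Hilbert space of holomorphic sections of Sobolev class
$W^{2,2}$. They are continuous on~$\overline O$. Put
\[ \sQ(O)=\{y\in\sH(O,A)^n:\ \f(y,0)=0,\ y\not\equiv0
   \text{ on each component of }O\}. \]
The \emph{base divisor} $B$ of $y$ is the divisor of its common zeros.
Dividing by it gives a section $y'$ of $Y_{A(-B)}$.

\subsection{Free solutions}

For $y\in\sQ(C)$, let $\sK_y$ be the pull-back by $y'$ of the relative tangent
bundle of $Y_{A(-B)}$. For $y\in M_E$, with $A=\mathscr O(E)$, put $y'=y$ and
$B=0$, and use $\sE$ instead. We call $y$ \emph{$q$-free} if
$H^1(\sK_y(-G))=0$ for all effective divisors $G$ of degree~$\leq q$.

\begin{lemm}\label{free}
The points of $\sQ(C)$ with base divisor of degree $b$ form a set of dimension
$\leq N+ug-2b$. Given $q$ and~$s$, for $e$ large, the points of $\sQ(C)$ or of
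$M_E$ which are not $q$-free form a set of dimension $<N-s$.
\end{lemm}
\begin{proof}
A point of $\sQ(C)$ is determined up to a scalar by $B$ and a point of
$\Mor_{e-b}(C,D)$. The first bound follows from Proposition~\ref{dominant} and
$\iota\geq3$.

Suppose that the second fails. The dimension losses below are bounded
independently of~$e$. There is a family of points which are not $q$-free, of
dimension $\geq N-s$, and its base degree is bounded by the first assertion.
Fix $B$, and fix the restriction of $y'$ to an effective divisor $G_1$ of degree
$q+2g$. We obtain an irreducible family $W$ of dimension $N-O(1)$.

For $y\in W$, Serre duality gives a non-zero map $\sK_y\to\omega_C(G)$ with
$\deg G\leq q$. The tangent vectors to~$W$ vanish on~$G_1$, so this map kills
them. By generic smoothness, $W$ sweeps out a proper subvariety of $Y_A$, or
of~$\sE$. There is thus a polynomial $\Theta(y)$ over $\C(C)$ which vanishes
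on~$W$ but not on the generic fibre. Choose it of least degree. Its leading form
$\Theta_0$ is then not in the ideal of~$Y$, for otherwise the equations would
allow us to lower the degree.

The asymptotic cone of $W$ in $H^0(A)^n$ has dimension $\dim W$, lies in
$\sQ(C)\cup\{0\}$, and satisfies $\Theta_0=0$. By the first assertion, it gives
a family of maps $C\to D$ of degree $e-O(1)$ and dimension $\iota e-O(1)$. This
family is not dominant, contrary to Proposition~\ref{dominant}.
\end{proof}

\subsection{Local conditions}\label{types}

Fix a finite set $P\subset O$ and an integer $m\geq1$. We consider two types of
complexes $\sF$ on $\sQ(O)$, each with a \emph{codimension}~$c$.

\emph{Type I.} Let $J=(A|_{mP})^n$. Inside the smooth variety of sections of
$Y_A$ over $mP$, take a smooth irreducible $\C^*$-stable locally closed
subvariety $\Sigma$ of codimension~$c$, with a local system~$\sL$. Let $\sG$ be
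the derived direct image of $\sL$ in~$J$, and let $\sF$ be its pull-back to
$\sQ(O)$.

\emph{Type II.} Here $A=\mathscr O(E)$ and $m=1$. For $x\in P$ choose
$a_x\in\sE_x$. Put $\Lambda_x=\C^*a_x$ if $x\in\supp E$, and
$\Lambda_x=\{a_x\}$ otherwise. Let $\sL$ be a local system of rank one on
$\Lambda=\prod\Lambda_x$, and let $c=u|P|-\dim\Lambda$. Put
\begin{align*}
\sT(O)&=\{(y,\mu)\in\sH(O,A)^n\times\R_{\geq0}:\ \f(y,\mu z)=0,\
   y\in\sQ(O)\text{ if }\mu=0\},\\
\sT^+(O)&=\{(y,\mu)\in\sT(O):\ \mu>0,\ (y/\mu)|_P\in\Lambda\}.
\end{align*}
Let $\sG$ be the derived direct image of $\sL$ from $\sT^+(O)$ to $\sT(O)$, and
let $\sF$ be its restriction to $\sQ(O)=\{\mu=0\}$. One has
$\sT^+(C)=M_E(\Lambda)\times\R_{>0}$, where $M_E(\Lambda)$ consists of the
solutions of $\f(y,z)=0$ with $y|_P\in\Lambda$. On $\sQ(C)$, the complex $\sF$
is a complex of nearby cycles.

For both types, restriction $\rho$ to a smaller multidisc gives a morphism
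$\rho^*\sF\to\sF$. From now on, \emph{$e$ large} means large in terms of bounds
for $m$ and~$|P|$ and of the other fixed integers, uniformly in all remaining
data.

\begin{lemm}\label{deep}
For $e$ large, $\sF$ has depth $\geq N-c$ on $\sQ(C)$, and on $\sQ(C)\cup\{0\}$
in type~I. So has $\sL$ on the space of global solutions with jets in $\Sigma$,
or with values in~$\Lambda$.
\end{lemm}
\begin{proof}
The points of $H^0(A)^n$ which satisfy the condition on $mP$ form a manifold of
dimension $n\,h^0(A)-rm|P|-c$. On its closure the equations hold on $mP$, so
$\sum h^0(A^{d_i})-rm|P|$ equations remain. Apply~\S\ref{depth}.
\end{proof}

By Lemmas~\ref{free} and~\ref{deep}, removing the points which are not $q$-free
does not change the cohomology of these complexes in any fixed range of degrees,
for $e$ large.

\section{Proof of the theorems}\label{s4}

\subsection{Local results}

Put $m_b=m+\delta b$. Let $y\in\sQ(O)$ have base degree~$b$. We call $y$
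\emph{regular} if $O$ is a multidisc and $y$ has no zero on $\partial O$, or if
$O=C$ and $y$ is $m_b(b+|P|)$-free.

Stratify $\Sym^bC$ by the multiplicities at the points of $P$ and the list of
multiplicities elsewhere. For a stratum $\beta$, let $\sQ(O)_\beta$ be the set
of regular points with base divisor in~$\beta$. Let $J_\beta$ be the smooth
variety of pairs formed by $B\in\beta$ and a section of $Y_{A(-B)}$ over
$m_b(P\cup\supp B)$. Taking the jet of $y'$ defines
$\pi\colon\sQ(O)_\beta\to J_\beta$.

\begin{prop}\label{A}
The set $\sQ(O)_\beta$ is a manifold and $\pi$ is a submersion. Let $\sF$ be of
type~I or~II. There is a finite stratification of $J_\beta$ by smooth
$\C^*$-stable subvarieties~$\Sigma'$, independent of~$O$, such that the local
cohomology sheaves of $\sF$ along $\pi^{-1}(\Sigma')$:
\begin{enumerate}
\item are locally constant;
\item vanish in degrees $<2b+\codim\Sigma'-c$;
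\item commute with restriction to multidiscs containing $P\cup\supp B$.
\end{enumerate}
Moreover, near a regular point of $\sQ(O)$, the space $\sT(O)$ is the product of
a ball and a finite-dimensional model, compatibly with $\mu$, the base divisors
and the conditions on~$P$. This model is the part $\mu\in\R_{\geq0}$ of a
complex analytic germ.
\end{prop}

\begin{prop}\label{B}
In type~I, the map $\RG(J,\sG)\to\RG(\sQ(O),\sF)$ is an isomorphism for every
multidisc $O\supset P$.
\end{prop}

\begin{prop}\label{Cc}
In type~II, let $O$ be a disc, and suppose that $O\cap\supp E\subset P$ and
$|P|\leq1$. Then $\RG(\sT^+(O),\sL)\to\RG(\sQ(O),\sF)$ is an isomorphism. The
map $(y,\mu)\mapsto y/\mu$ is a weak equivalence from $\sT^+(O)$ to the space of
continuous sections of $\sE$ over $\overline O$ with values in $\Lambda$ on~$P$.
\end{prop}

We assume these three propositions for the rest of this section.

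\subsection{Filtration by base points}\label{filt}

For data of type~I, let $\Hol_\Sigma(K)$ be the space of sections of $Y_A$,
holomorphic near~$K$, with jets in~$\Sigma$. Let $\Top_\Sigma(K)$ be the space
of pairs formed by a continuous section over $K$ and a point of $\Sigma$ with
the same values on~$P$. Put
\[ \Err(\Sigma,\sL)=\operatorname{Cone}\big(\RG(\Top_\Sigma(C),\sL)\to
   \RG(\Hol_\Sigma(C),\sL)\big). \]
Consider the assertion
\[ (\mathrm H_\nu)\qquad\text{for $e$ large,}\quad
   \Err(\Sigma,\sL)\in\mathrm D^{\geq\nu-c}. \]
The shift by the codimension $c$ is what will make an induction possible.

Fix $k$ and a cover as in Lemma~\ref{cover}. For $I\neq\emptyset$, choose
multidiscs $O_{I,l}$ shrinking to $K_I$ as $l\to\infty$, compatibly with the
inclusions between the~$K_I$. Cohomology on $\sQ(K_I)$, with or without
supports, means the derived inverse limit over $l$ of the cohomology on
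$\sQ(O_{I,l})$; the same goes for $\sT^+(K_I)$. Using functorial flasque
resolutions, we obtain a cube $(\RG(\sQ(K_I),\sF))_I$. Let $\Tot_{\geq b}(\sF)$
be its total complex with supports in the closed sets of points which have at
least $b$ base points in~$K_I$, counted with multiplicity.

\begin{lemm}\label{key}
Assume $(\mathrm H_\nu)$, and let $\sF$ be of type~I or~II. For $e$ large and
$b_1\in\{0,1\}$,
\[ \Tot_{\geq b_1}(\sF)\in\mathrm D^{\geq\min(\nu+2b_1,\,k/2)-c}. \]
\end{lemm}
\begin{proof}
Refine the strata $\Sigma'$ so that each is smooth over its image in $\Sym^bC$,
this image being smooth. The conclusions of Proposition~\ref{A} are preserved.
Triangulate $\Sym^bC$ semialgebraically, compatibly with these images and with
the $\Sym^bK_i$. By Hardt's theorem, we may assume that each $\Sigma'$, and its
inverse image in $\sQ(C)_\beta$, is a trivial bundle over each open
simplex~$\sigma$.

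Filter the spaces by closed subsets: first by the degree $b$ of the base
divisor on~$K_I$, then by the simplex $\sigma$ containing this divisor, then by
the stratum~$\Sigma'$. Enlarging $K_I$ either keeps the divisor or increases
its degree. Hence this defines a filtration of the cube by supports. Consider
the graded piece of $(b,\sigma,\Sigma')$. Its term of index $I$ is zero unless
\[ I\subset I_0=\{i:\ \sigma\subset\Sym^bK_i\},
   \qquad\text{and one has}\quad |I_0|\geq k-2b. \]

For $I\neq\emptyset$, we may restrict this term to the regular points whose
base divisor on all of $O_{I,l}$ lies in~$\sigma$. Indeed, the stratum at
level~$l$ is the increasing union, over $l'\geq l$, of the open sets of points
with this property at level~$l'$, so the derived limits agree. For
$I=\emptyset$ and $b\leq k+ug$, we also restrict to the regular points. By
Lemmas~\ref{free} and~\ref{deep}, the part discarded lies in
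$\mathrm D^{\geq k}$ for $e$ large.

By Proposition~\ref{A}, the graded piece is now a finite extension of cubes of
cohomology with coefficients in compatible local systems, placed in degrees
\[ p\geq2b+\codim\Sigma'-c. \]
If $I_0=\emptyset$, then $2b\geq k$ and we are done. Otherwise, choose
$B\in\sigma$. By \S\ref{oka} and the triviality over~$\sigma$, we may pass to the
fibres over~$B$. These are the spaces $\Hol_{\Sigma'_B}(K_I)$ for the line bundle
$A(-B)$, where for $I=\emptyset$ we put back the non-regular points as at the end
of~\S\ref{types}. For $I\neq\emptyset$, they are weakly equivalent to
$\Top_{\Sigma'_B}(K_I)$, which fibres over $\Sigma'_B$ with simply connected
fibres. So each of our local systems comes from a local system $\sL'$
on~$\Sigma'_B$.

The total complex for $\sL'$ is therefore an extension of
$\Err(\Sigma'_B,\sL')$ by the total complex of the topological cube. The first
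lies in degrees $\geq\nu-\codim\Sigma'$, by $(\mathrm H_\nu)$ applied to the
components of~$\Sigma'_B$. The second lies in degrees $\geq k/2-b$, by
Lemma~\ref{weiss}. After the shift by~$p$, the piece lies in degrees
$\geq\min(\nu+2b,k/2)-c$.

There remains the part with $b>k+ug$. For $I\neq\emptyset$, each of its terms is
a derived limit of extensions of complexes in degrees $\geq2b-c\geq2k-c$. For
$I=\emptyset$, the same bound $2k-c$ follows from Lemmas~\ref{free}
and~\ref{deep}. Its total complex thus lies in $\mathrm D^{\geq k-c}$.
\end{proof}

\subsection{Curves in the boundary}

\begin{prop}\label{boundary}
The assertion $(\mathrm H_\nu)$ holds for every~$\nu$.
\end{prop}
\begin{proof}
It is trivial for $\nu<0$. Assume $(\mathrm H_{\nu-1})$, take $k=2\nu+2$, and
let $\sF$ be of type~I. Since $\sG$ is conic, the cohomology of $\sF$ on the
cone $\sQ(C)\cup\{0\}$ is $\sG_0=\RG(J,\sG)$. By Lemma~\ref{deep}, removing the
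vertex changes nothing in degrees $<N-c-1$. With Proposition~\ref{B}, this shows
that $\Tot_{\geq0}(\sF)$ is acyclic in any fixed range, for $e$ large.

By Lemma~\ref{key}, $\Tot_{\geq1}(\sF)\in\mathrm D^{\geq\nu+1-c}$. The cone of
$\Tot_{\geq1}(\sF)\to\Tot_{\geq0}(\sF)$ therefore lies in
$\mathrm D^{\geq\nu-c}$. This cone is the contribution of the points without
base points. At those which are regular, the jet map is a submersion. Hence, in
our range, the cone is the total complex of $(\RG(\Hol_\Sigma(K_I),\sL))_I$.
Compare it with the topological cube, using \S\ref{oka} and Lemma~\ref{weiss}.
We find $\Err(\Sigma,\sL)\in\mathrm D^{\geq\nu-c}$.
\end{proof}

\subsection{Integral points: Proof of Theorem~\ref{topo}}

Let $\sF$ be of type~II, with $P\supset\supp E$. We first study the maps
\begin{equation}\label{sp}
\RG(\sT^+(K_I),\sL)\longrightarrow\RG(\sQ(K_I),\sF).
\end{equation}

Let $I=\emptyset$. The space $\sT(C)/\R_{>0}$ is compact, and its part $\mu>0$
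is the affine variety $\{\f(y,z)=0\}$. The fibre of~\eqref{sp} is the compactly
supported cohomology of $\sG$ on this variety. It vanishes in degrees $<N-c$, by
Lemma~\ref{deep} and~\S\ref{depth}.

For $I\neq\emptyset$, we claim that \eqref{sp} is an isomorphism. By
Proposition~\ref{Cc}, it suffices to show that both sides are tensor products
over the components of~$K_I$. This is clear on the left. On the right, filter by
the products of the strata of~\S\ref{filt} attached to the components. As there,
only regular points matter, and large base degrees do not contribute to a given
range. At regular points, the last assertion of Proposition~\ref{A} allows us to
apply the K\"unneth formulas for nearby cycles and for local cohomology
\cite[Chapter~1]{Sch}. The strata have cohomology of finite type, by
\S\ref{oka}. So the K\"unneth map is an isomorphism on each graded piece, which
proves the claim.

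By Proposition~\ref{boundary} and Lemma~\ref{key},
$\Tot_{\geq0}(\sF)\in\mathrm D^{\geq k/2-c}$. The same then holds for the cube
on the left of~\eqref{sp}. Compare this cube with that of continuous sections,
using Proposition~\ref{Cc} and~\S\ref{sections}. Let $\Top(\Lambda)$ be the
space of continuous sections over $C$ with values in $\Lambda$ on~$P$. Since $k$
is arbitrary, for every~$\nu$ and $e$ large,
\begin{equation}\label{cone}
\operatorname{Cone}\big(\RG(\Top(\Lambda),\sL)\to\RG(M_E(\Lambda),\sL)\big)
\in\mathrm D^{\geq\nu}\quad\text{for all $\sL$ of rank one.}
\end{equation}

It remains to replace the factors $\Lambda_x\simeq\C^*$ by points, one at a time.
We show that each replacement preserves~\eqref{cone}, with $\nu-2$ in place
of~$\nu$. The proof of Lemma~\ref{deep} applies to these smaller sets~$\Lambda$.
So we may restrict throughout to the $|P|$-free points, where evaluation on $P$
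is smooth.

Form the cone in~\eqref{cone} relatively to $\Lambda_x$. This gives a
constructible complex $\mathscr R$ on~$\C^*$, bounded below, with
$\RG(\mathscr R\otimes\sL')\in\mathrm D^{\geq\nu}$ for all $\sL'$ of rank one.
A perverse sheaf on $\C^*$ has cohomology in degrees $-1$ and $0$ only. Hence
each perverse cohomology sheaf $\mathscr R^i$ with $i<\nu$ satisfies
$\RG(\mathscr R^i\otimes\sL')=0$ for all~$\sL'$. Its Euler characteristic is the
total dimension of its vanishing cycles, so $\mathscr R^i$ is a shifted local
system. A non-zero local system on $\C^*$ has a twist with non-zero cohomology,
so $\mathscr R^i=0$. The costalk of $\mathscr R$ at $a_x$ thus lies in
$\mathrm D^{\geq\nu}$. By smoothness, it is the cone for the fibres over~$a_x$,
shifted by~$[-2]$. This proves Theorem~\ref{topo}.\qed

\subsection{Conclusion: Proof of Theorem~\ref{main}}\label{concl}

We now use rational coefficients, and determine the mixed Hodge structure of
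$M=M_E(a)$ in the stable range. The classes below are algebraic versions of
those of Bendersky and Gitler~\cite{BG}.

For a pair $W=(W_1,W_0)$ of semialgebraic sets, let $W^{[j]}$ be the pair formed
by $W_1^j$ and the set of points with two equal coordinates or with a coordinate
in~$W_0$. Filtering by diagonals, one sees by induction on $j$ that this functor
preserves homology equivalences. With $C'=C\setminus P$, one has
$H^*((C,P)^{[j]})=H^*_c(\Conf_jC')$.

Blow up the points $a_x$ in $\sE$ and remove the strict transforms of the
fibres~$\sE_x$. The result $\sE'\to C$ is smooth, its fibres over $P$ are affine
spaces, and its space of sections is~$M$. As in~\S\ref{sections}, its spaces of
continuous sections are weakly equivalent to the spaces $\Top(K_I)$ of sections
of $\sE$ with value~$a$.

Choose $\phi_0\in M$, which exists by Theorem~\ref{topo}, and let $R$ be the
closure of $\phi_0(C')$ in~$U$. There are morphisms of algebraic pairs
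\[ W=(\sE',\phi_0(C)\cup\sE'_P)\longleftarrow
 (C'\times U,\ \text{graph of }\phi_0)\longrightarrow(U,R). \]
The left one is a homology equivalence, by the Gysin sequence. The closed subset
in $(U,R)^{[j]}$ is affine of dimension $\leq ju-2$, so that
$H^{ju}((U,R)^{[j]})=H^u(U)^{\otimes j}$. Transport these classes to $W^{[j]}$
and pull them back by the evaluation $M\times(C,P)^{[j]}\to W^{[j]}$. We obtain
morphisms of mixed Hodge structures
\[ \theta_j\colon\big(H^u(U)^{\otimes j}\otimes H^p_c(\Conf_jC')^\vee\big)^{S_j}
   \longrightarrow H^{ju-p}(M). \]

\begin{lemm}\label{hodge}
The sum of the $\theta_j$ is an isomorphism in any fixed range of degrees, for
$e$ large.
\end{lemm}
\begin{proof}
Choose cocycles on $W^{[j]}$ representing the above classes. Slant product with
them gives a map, functorial in~$K$, from
\[ \bigoplus_j\big(H^u(U)^{\otimes j}\otimes C_*((K,P)^{[j]})\big)^{S_j} \]
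to the cochains on the space of continuous sections of $\sE'$ over~$K$. By
Theorem~\ref{topo}, it suffices to show that it is a quasi-isomorphism for $K=C$.

Let $I\neq\emptyset$, and suppose that $s$ components of $K_I$ miss~$P$. Then
$\Top(K_I)\simeq U^s$, and the homology of $(K_I,P)^{[j]}$ is spanned by the
injections $\{1,\dots,j\}\to\{1,\dots,s\}$. So for $K=K_I$ our map is the
K\"unneth isomorphism.

The total complex of the $j$th summand is computed by the homology of
$(C,P)^{[j]}$ relative to $\bigcup_iK_i^j$. It vanishes if $j<k/2$, and lies in
degrees $\geq j(u-2)\geq k/2$ otherwise. The total complex of the target lies in
$\mathrm D^{\geq k/2}$ by Lemma~\ref{weiss}. Let $k$ tend to infinity.
\end{proof}

By Lemma~\ref{free}, $M_E(a)$ is smooth of dimension $N'=N-u|P|$ outside a
closed subset whose codimension tends to infinity. Poincar\'e duality therefore
holds in any fixed range. Since $H^i_c$ has weights $\leq i$,
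Lemma~\ref{hodge} gives
\[ \Lef^{-N'}[M_E(a)]\longrightarrow\mathfrak S(C\setminus P),
   \qquad\text{uniformly in $a$.} \]

Take $P=\supp E$, and let $\varpi$ be the evaluation from the $|P|$-free locus of
$M_E$ to~$Y^P$. It is smooth, so $\mathrm R^{2N'-i}\varpi_!\Q$ is the sheaf of
$i$th homology groups of the fibres. In the stable range, Theorem~\ref{topo}
identifies it with the corresponding sheaf for continuous sections. The latter
is constant, because $Y$ is simply connected. On the strata of a suitable
stratification of~$Y^P$, it underlies an admissible variation of mixed Hodge
structures~\cite{Saito}, which is constant since its monodromy is trivial. The
Leray spectral sequence then gives, as $\deg E\to\infty$ with $\supp E=P$,
\[ \Lef^{-N}[M_E]\longrightarrow(\Lef^{-u}[Y])^{|P|}\,
   \mathfrak S(C\setminus P). \]

One has $[Y]=(\Lef-1)[D]$ and, for $P\subset S$,
$\mathfrak S(C\setminus P)=\mathfrak S(C_0)(\Lef^{-u}[U])^{|S|-|P|}$. Moreover,
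\[ Z_U(T)=\Lef^{u(1-g)}\sum_{\supp E\subset S}
   \Lef^{-N}[M_E]\,(\Lef T)^{\iota\deg E}. \]
Replacing each $\Lef^{-N}[M_E]$ by its limit yields the rational function of
Theorem~\ref{main}. The coefficient of $(\Lef T)^h$ in the difference is a finite
sum of classes whose weights tend uniformly to~$-\infty$. This proves
Theorem~\ref{main}.

The limit of $\Lef^{-N}[M_E]$ is $1$ plus terms of negative weight. So for
$\deg E$ large, $M_E$ has dimension~$N$ and a single component of that dimension.
Counting equations shows that every component has dimension $\geq N$, and
Corollary~\ref{coro} follows.\qed

\section{Local structure of the spaces of solutions}\label{s5}

The next lemma is an analytic variant of the theorem of Grinberg--Kazhdan and
Drinfeld on arc spaces~\cite{Dr}. In it, $\mu$ is complex, and we write
$\Phi_O(y,\mu)=\f(y,\mu z)$. In type~I, take $z=0$ and ignore~$\mu$.

\subsection{Flows}

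For $\alpha\subset\{1,\dots,n\}$ of cardinality $r+1$, let $\xi_\alpha(y,z)$ be
the vector field in the variables $(y_i)_{i\in\alpha}$ whose coefficients are
the signed maximal minors of $(\partial\f/\partial y_i)_{i\in\alpha}$. These
fields are homogeneous of degree $\delta\geq1$ and annihilate~$\f$. They generate
the kernel of $\partial\f/\partial y$ wherever this matrix has rank~$r$. By
Setting~2, this is so at all non-zero solutions.

Let $O_0$ be a multidisc on which $A$ is trivialized. Let $\mathfrak g$ be the
space of families $\gamma=(\gamma_\alpha)$ of functions in $\sH(O_0)$ vanishing
on~$mP$. For $\gamma$ small, define $\gamma\cdot y$ by applying to each $y(t)$
the time-one flow of $\sum\gamma_\alpha(t)\xi_\alpha(\,\cdot\,,\mu z(t))$. This
operation is holomorphic. It preserves $\Phi_{O_0}$, the parameter~$\mu$, the
jets on $mP$, and the divisor of zeros of $(y,\mu z)$.

\begin{lemm}\label{flow}
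Let $(y,\mu)$ be a zero of $\Phi_O$ such that $(y,\mu z)$ has no zero on
$\partial O$, and let $B$ be its divisor of zeros. If $O=C$, suppose that $\mu=0$
and that $y$ is regular. Let $O_0\subset O$ be a multidisc containing
$P\cup\supp B$.
\begin{enumerate}
\item The map $\Theta\colon\Phi_O^{-1}(0)\times\mathfrak g\to\Phi_{O_0}^{-1}(0)$,
given by restriction followed by the flow, is near $((y,\mu),0)$ a projection
whose fibre is a ball.
\item If $O_0=O$, the flows identify $\Phi_O^{-1}(0)$, near $(y,\mu)$, with the
product of a ball and an analytic subset of a manifold of dimension at most
$u(\delta\deg B+m|P|)+1$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $\Jac\colon A^n\to\bigoplus A^{d_i}$ be the matrix $\partial\f/\partial y$
evaluated at $(y,\mu z)$. Its kernel $\sK$ is a bundle of rank~$u$, and its
cokernel is a torsion sheaf supported on~$B$. The $\xi_\alpha(y,\mu z)$ generate
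$\sK(-\delta B)$.

On a multidisc, the functions of class $\sH$ form a Banach algebra whose
spectrum is the closure, and in which one can divide out interior zeros. Hence
finitely many functions without a common zero on the boundary generate the ideal
of their common zeros. Applied to the minors of $\Jac$, this gives three facts:
\begin{itemize}
\item the cokernel of $\Jac$ on sections of class $\sH$ is
$H^0(\operatorname{Coker}\Jac)$;
\item the sections of $\sK$ surject onto their jets along any effective divisor;
\item the derivatives of the flows are the sections of $\sK(-\delta B-mP)$.
\end{itemize}
For $O=C$ one has $\sK=\sK_y(B)$. The first fact, and the second for the divisor
$\delta B+mP$, then follow from regularity and $H^1(A)=0$.

In the target of $\Phi_O$, choose a subspace $W$ mapping isomorphically onto
$H^0(\operatorname{Coker}\Jac)$, and identify it with its restriction to~$O_0$.
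Near our point, $\Phi_O^{-1}(W)$ and $\Phi_{O_0}^{-1}(W)$ are manifolds. On each,
$\mu$ is a submersion whose fibre has the sections of $\sK$ as tangent space. By
the last two facts,
\[ \Theta\colon\Phi_O^{-1}(W)\times\mathfrak g\to\Phi_{O_0}^{-1}(W) \]
is a submersion. It commutes with the maps to~$W$, whence~(1). For~(2), restrict
$\Theta$ to the product of a submanifold complementary to the directions of the
flows and a subspace of $\mathfrak g$ mapping isomorphically onto these
directions. It becomes a local isomorphism.
\end{proof}

\subsection{Proof of Proposition~\ref{A}}

The last assertion is Lemma~\ref{flow}(2). The set $\sQ(O)_\beta$ is
parametrized by the pairs $(B,y')$. The above surjectivity statements, applied to
$y'$ and the divisor $m_b(P\cup\supp B)$, show that it is a manifold and that
$\pi$ is a submersion.

Let $\sC_O$ be the local cohomology complex of $\sF$ along $\sQ(O)_\beta$.
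Pull-back under a projection with ball fibres commutes with direct images and
with local cohomology, and the flows preserve all the data. By
Lemma~\ref{flow}(1), the pull-backs of $\sC_{O_0}$ by $\Theta$ and of $\sC_O$ by
the first projection agree. Setting $\gamma=0$ gives
$\rho^*\sC_{O_0}\simeq\sC_O$.

The flows move $y'$ submersively within its congruence class modulo
$(\delta-1)B+mP$. This class contains the fibre of $\pi$ through~$y$. So the
cohomology sheaves of $\sC_{O_0}$ are locally constant on the fibres of~$\pi$.
Locally, $\sC_{O_0}$, and hence $\sC_O$, is therefore the pull-back of a germ of
complex $\overline\sC$ on~$J_\beta$. Up to isomorphism, this germ depends only
on~$\pi(y)$: on small enough discs, two points with the same jets are joined in
a fibre of~$\pi$ by a straight line in charts of~$Y$. This gives~(3) for any
stratification. It also allows us to check (1) and~(2) on any global model.

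Such a model exists at every point of~$J_\beta$. By weak approximation for the
constant rationally connected family $C\times D$~\cite{HT}, there are maps
$\phi\colon C\to D$ of arbitrarily large degree with the required projective
jets. Choose a section of $\phi^*\mathscr O(1)\otimes A^{-1}(B)$ with suitable
invertible jets along $P\cup\supp B$, and let $E_1$ be its divisor. We obtain a
section of $Y_{A(E_1-B)}$ with the given jets. The space of such sections has
bounded expected codimension, so it contains a regular point by
Lemma~\ref{free}. Finally, replacing $A$ by $A(E_1)$, and $E$ by $E+E_1$ in
type~II, changes nothing near $P\cup\supp B$.

On such a model, $\sF$ is algebraically constructible and $\pi$ is smooth. Let
$J'\subset J_\beta$ be closed, irreducible and $\C^*$-stable. It follows that the
local cohomology of $\overline\sC$ along $J'$ is locally constant on a dense
smooth Zariski open subset of~$J'$. The largest such subset $\Sigma'$ is
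$\C^*$-stable, because scaling preserves $\sF$ up to isomorphism. Noetherian
induction gives a stratification satisfying~(1).

In the model, with its own value of~$N$,
\[ \dim\pi^{-1}(\Sigma')=N-\iota b+\dim\beta-\codim\Sigma'
   \leq N-2b-\codim\Sigma', \]
because $\dim\beta\leq b$ and $\iota\geq3$. Lemma~\ref{deep} now gives~(2).\qed

\section{Contraction of holomorphic discs}\label{s6}

\subsection{Rescaling}

Identify a disc $O$ with the unit disc, centred at the point of $P$ in the
situation of Proposition~\ref{Cc}. Trivialize $A$ so that $z=t^\varepsilon$;
in type~I we only use the part $\mu=0$, and take $\varepsilon=0$. Choose the
Hilbert norm so that the monomials are orthogonal. For $0<\lambda\leq1$, put
\[ h_\lambda(y,\mu)=(y(\lambda t),\lambda^\varepsilon\mu). \]
These maps act on $\overline\sT=\sT(O)/\R_{>0}$ and preserve the images of
$\sQ(O)$ and $\sT^+(O)$.

For $p>\max(1,\varepsilon)$, let $\sP_p\subset\overline\sT$ be the compact
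subset where $y$ is a polynomial of degree $\leq p$. Writing $y_{\leq p}$ for the
Taylor polynomial of~$y$, put
\[ \overline\sT_p=\{\,\|(y,\mu)\|<p\,\|(y_{\leq p},\mu)\|\,\}. \]
These open sets increase to $\overline\sT$, and $\overline\sT_p$ contains~$\sP_p$.

Let $\sN$ be either the constant sheaf on $\{\mu=0\}$, or the extension by zero
of $\sG|_{\mu>0}$. In both cases there are morphisms $h_\lambda^*\sN\to\sN$,
defined in a family over~$\lambda$, and equal to the identity for $\lambda=1$.

\begin{lemm}\label{attract}
The restriction $H^i(\overline\sT_p,\sN)\to H^i(\sP_p,\sN)$ is injective.
\end{lemm}
\begin{proof}
The map $h_\lambda$ multiplies $\|y-y_{\leq p}\|$ by at most $\lambda^{p+1}$, and
$\|(y_{\leq p},\mu)\|$ by at least~$\lambda^p$. So it preserves
$\overline\sT_p$ and, by compactness, sends it into any given neighbourhood of
$\sP_p$ when $\lambda$ is small. A class $\alpha$ which vanishes on $\sP_p$
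vanishes on a neighbourhood, so that $h_\lambda^*\alpha=0$. By homotopy
invariance, $\alpha$ is the image of $h_\lambda^*\alpha$.
\end{proof}

\subsection{Proof of Proposition~\ref{B}}

We first show that $\sQ(O)$ is acyclic. The polynomial solutions of $\f(y,0)=0$
of degree $\leq p$ form a cone defined by $\sum(d_ip+1)$ equations in $n(p+1)$
variables. Its constant sheaf has depth $\geq\iota p+u$, so its link is acyclic
in degrees $<\iota p$. For one disc, the assertion follows from
Lemma~\ref{attract} by letting $p\to\infty$. For a multidisc, the same proof
applies to the product, normalizing and rescaling in each factor.

Since $\sG$ is conic, the cone $\sG'$ of the map from the constant complex
$\RG(J,\sG)$ to $\sG$ has zero stalk at~$0$. It remains to show that its
pull-back $\sF'$ to $\sQ(O)$ has no cohomology. Choose $\chi\in\sH(O)$ which
vanishes on $mP$, is non-constant on the components meeting~$P$, and equals $1$
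on the others. Consider
\[ \sQ(O)\times[0,1]\to\sQ(O),\qquad(y,s)\mapsto(1-s+s\chi)\,y. \]
This map multiplies the jets by $1-s$. The pull-back of $\sF'$ is therefore the
external product of $\sF'$ with the extension by zero of the constant sheaf on
$[0,1)$, which has no cohomology. The identity of $\RG(\sQ(O),\sF')$ factors
through the cohomology of this pull-back, by restriction to $s=0$. Hence it is
zero.\qed

\subsection{Proof of Proposition~\ref{Cc}}

The fibre of $\RG(\sT^+(O),\sL)\to\RG(\sQ(O),\sF)$ is $\RG(\overline\sT,\sN)$,
where $\sN$ is the extension by zero of $\sG|_{\mu>0}$. By Lemma~\ref{attract},
it suffices to show that $H^i(\sP_p,\sN)=0$ for $p$ large in terms of~$i$. This
group is $H^i_c(V_p,\sG)$, where $V_p$ is the affine variety of solutions of
$\f(y,t^\varepsilon)=0$ of degree~$\leq p$. The constant sheaf on $V_p$ has depth
$\geq\iota p$.

At a point of $V_p$, the divisor of zeros of $(y,t^\varepsilon)$ has degree at
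most~$\varepsilon$. By Lemma~\ref{flow}(2), $\sG|_{V_p}$ is locally the pull-back
of a constructible complex $\sG_1\in\mathrm D^{\geq0}$ by a holomorphic map to a
manifold of dimension at most $s=u(\delta\varepsilon+1)+1$. This pull-back is the
restriction of $\C_{V_p}\boxtimes\sG_1$ to the graph of the map, which is defined
by at most $s$ equations. So it has depth $\geq\iota p-s$, and
$H^i_c(V_p,\sG)=0$ for $i<\iota p-s$. As $s$ does not depend on~$p$, the first
assertion follows.

If $\varepsilon=0$, shrinking the disc retracts both the holomorphic and the
continuous sections onto $U$, or onto the prescribed point. Suppose that
$\varepsilon>0$. Consider the points $(y,\mu)\in\sT(O)$ such that
$y(0)\in\Lambda$ and $(y,\mu z)$ has no zero on~$\overline O$. They form a Hilbert
manifold with boundary $\{\mu=0\}$ and interior $\sT^+(O)$. As $\lambda\to0$, the
maps $h_\lambda$ retract it onto the constants~$\Lambda$. Hence
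$\sT^+(O)\to\Lambda$ is a weak equivalence. The same holds for continuous
sections by~\S\ref{sections}.\qed

\end{document}
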